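\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hs}{\mathscr{H}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title{Almost global existence for quasi-linear Klein-Gordon equations with confining potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that smooth solutions of size $\epsilon$ of quasi-linear Hamiltonian Klein-Gordon equations on $\R^d$, with a quadratic or more general confining potential, exist for times $\epsilon^{-r}$ for every $r$. This holds in any dimension, for all masses outside a set of Hausdorff dimension zero. For a quadratic potential, an analytic nonlinearity and Gelfand-Shilov data, the lifespan is at least $\exp(|\log\epsilon|^\gamma)$ for every $\gamma<4/3$. The frequencies are not separated and the nonlinearity contains second derivatives. We overcome this by combining a normal form with a Morawetz inequality, which remains useful although the spectrum is discrete.
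\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Let $V\ge0$ be a potential on $\R^d$ tending to infinity, the model case being $V=|x|^2$. We study the lifespan of the solutions of
\[
\begin{split}
(\partial_t^2-\Delta+V+m^2)v&=F(x,v,\partial v,\partial^2v),\\
(v,\partial_tv)|_{t=0}&=\epsilon(v_0,v_1),
\end{split}
\]
where $m>0$, the data are smooth and decaying, and $F$ is at least quadratic and derives from a Lagrangian.

If $V=0$ and $d\ge3$, linear waves decay fast enough for small localized solutions to be global (Klainerman \cite{K}, Shatah \cite{Sh}). With a confining potential nothing decays. As on a compact manifold, one then aims at \emph{almost global existence}: a lifespan $\epsilon^{-r}$ for any $r$, for almost every $m$. For semi-linear equations this was obtained on the circle by Bourgain \cite{Bo} and Bambusi \cite{Ba}, and on Zoll manifolds by Bambusi, Delort, Gr\'ebert and Szeftel \cite{BDGS}. Delort \cite{D1,D2} treated quasi-linear equations on the circle and on spheres. All these proofs rely on uniform gaps in the set of frequencies.

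The operator $\sqrt{-\Delta+|x|^2}$ has no such gaps. For $F=F(v)$ vanishing at order $\kappa+1$, Zhang \cite{Z} reached the time $\epsilon^{-4\kappa/3}$, and $\epsilon^{-25\kappa/18}$ if $d=1$, up to an arbitrarily small loss in the exponent. Other fixed powers, in this and related settings, are obtained in \cite{DI,Br}. Bernier, Faou and Gr\'ebert \cite{BFG} then found that on tori one can dispense with gaps by controlling a norm weaker than that of the data. Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI} proved in this way almost global existence for \emph{semi-linear} equations on all compact manifolds, and on $\R^d$ with a positive definite quadratic potential. Their result is the closest to ours.

The semi-linear structure is essential in \cite{BFG,BBGI}. The time derivative of a Sobolev energy is there controlled by a weaker norm, so high frequencies can only drift slowly. When $F$ contains second derivatives this gain is lost, and the energy inequality allows a growth like $e^{C\epsilon t}$. For quasi-linear equations on tori, Feola, Gr\'ebert and Iandoli \cite{FGI} obtain a lifespan given by a fixed power of $\epsilon$.

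We prove almost global existence for \emph{quasi-linear} equations, in every dimension, for a class of confining potentials containing all positive definite quadratic forms. The only information we use on the spectrum is its polynomial growth. We know of no earlier result of this type with a confining potential, even for $d=1$. For quadratic potentials and analytic nonlinearities we go beyond all powers of $\epsilon$, which seems to be new already for $F=v^{\kappa+1}$. Times of a comparable form are known for semi-linear equations on tori and on the circle, see \cite{FG,FM}.

The idea is the following. For $V=|x|^2$, a wave of frequency $\lambda$ crosses the region where the solution is localized in a time of order one, and comes back only after a time of order $\lambda$. It feels the nonlinearity during a fraction $1/\lambda$ of its life, and on average this restores the missing derivative. We make this rigorous in subsection \ref{sub-growth} with a Morawetz multiplier, and get a \emph{polynomial} bound for the growth of Sobolev norms. Such multipliers go back to \cite{M} and are classical for quasi-linear waves that scatter \cite{MS}. A related effect is local smoothing for Schr\"odinger equations with unbounded potentials \cite{YZ}.

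In section \ref{sec-long} we show that the solution stays extremely close, in a low norm, to a finite dimensional manifold of smooth functions. As in \cite{BFG,BBGI}, we do not remove the interactions containing one high mode of each sign, because they preserve the $L^2$ norm of the high modes. We observe that all the terms that must be removed have bounded generators, even for a quasi-linear equation, so no paradifferential calculus is needed. Interpolation between the two estimates closes the argument.

Let us state the limits of the result. As in \cite{BBGI}, the regularity of the data increases with $r$, and the norm that remains of size $\epsilon$ is weaker than that of the data. For the top norm we prove polynomial growth, not the uniform bound that \cite{Z} gives on its shorter interval.

\section{The quasi-linear Klein-Gordon equation}

\subsection{Sobolev spaces}

Let $d\ge1$, let $V\in C^\infty(\R^d)$ be non-negative, and set $W=(1+V)^{1/2}$. We assume that for some $c,\beta>0$ and $\theta\in(0,1]$
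\begin{equation}\label{V}
W\ge c\jx^\beta,\qquad |\partial^\alpha V|\le C_\alpha W^{2-\theta}\quad(\alpha\ne0).
\end{equation}
Positive definite quadratic forms satisfy (\ref{V}) with $\theta=1$. Other examples are $\jx^b$ with $b>0$ and $\sum_i x_i^{2n_i}$ with $n_i\ge1$. It follows from (\ref{V}) that
\begin{equation}\label{W}
|\partial^\alpha W^j|\le C_{\alpha,j}W^{j-\theta}\quad(\alpha\neq0),\qquad W^\theta\le C\jx,
\end{equation}
the second bound because $\nabla W^\theta$ is bounded.

Set $P=(-\Delta+W^2)^{1/2}$. Let $1\le\mu_1\le\mu_2\le\dots$ be its eigenvalues and $(\phi_j)$ a real orthonormal eigenbasis. We have
\begin{equation}\label{Weyl}
\mu_j\le Cj,\qquad j\le C\mu_j^{d+d/\beta}.
\end{equation}
The first bound follows by comparison with the Dirichlet problem in a cube. The second is the Golden-Thompson inequality $\mathrm{tr}\,e^{-tP^2}\le(4\pi t)^{-d/2}\int e^{-tW^2}dx$ at $t=\mu_j^{-2}$.

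For $s\in\R$, let $\Hs^s$ be the space with norm $\|f\|_s=\|P^sf\|_{L^2}$. This norm is increasing and log-convex in $s$. For $k\in\N$, let $\mathcal D_k$ be the set of operators $\Gamma=W^j\partial^\alpha$ with $j\in\N$ and $j+|\alpha|\le k$. We write $\asymp$ for two-sided bounds.

\begin{lem}\label{sob}
Let $k\in\N$.

(i) $\|f\|_k\asymp\sum_{\Gamma\in\mathcal D_k}\|\Gamma f\|_0$.

(ii) If $\Gamma\in\mathcal D_k$, then $\|[\Gamma,P^2]f\|_0\le C\|f\|_{k+1}^{1-\theta}\|f\|_k^\theta$.

(iii) If $k>d$, then
\[
\|fg\|_k\le C_k\|f\|_k\|g\|_k,\quad \|\nabla f\|_k\le C_k\|f\|_{k+1},\quad
\|af\|_k\le C_k\max_{|\alpha|\le k}\|\partial^\alpha a\|_{L^\infty}\|f\|_k .
\]
If $V$ is a positive definite quadratic form, one may take $C_k=k^{Ck}$.
\end{lem}

\begin{proof}
Let $[f]_k$ be the sum in (i). All powers of $P^2$ are essentially self-adjoint on $C_0^\infty$ \cite{Ch}, so we may take $f\in C_0^\infty$. By (\ref{V}) and (\ref{W}), $[\Gamma,P^2]f$ is a sum of terms bounded by $CW^{n-\theta}|\partial^\gamma f|$ with $n\ge1$ and $n+|\gamma|\le k+1$. H\"older's inequality gives (ii) for the norms $[\,\cdot\,]$.

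Statement (i) is clear for $k=0,1$, and $[P^2f]_k\le C[f]_{k+2}$. For $\Gamma\in\mathcal D_{k+1}$ write
\[
\|\Gamma f\|_1^2=\langle\Gamma P^2f,\Gamma f\rangle+\langle[P^2,\Gamma]f,\Gamma f\rangle .
\]
In the first term, move one factor $W$ or one derivative to the right. Summing over $\Gamma$, we get $[f]_{k+2}\le C([P^2f]_k+[f]_{k+1})$, and (i) follows by induction.

For (iii) we use (i) and the Leibniz rule, and put the factor with fewer derivatives in $L^\infty$. Let now $V$ be quadratic. For $|\gamma|+|\alpha|\le k$, the operator $x^\gamma\partial^\alpha$ is a combination of at most $C^k$ products of creation and annihilation operators. Each product is a weighted shift in the Hermite basis, with weights at most $(Ck\mu_j^2)^{k/2}$. Hence $\|x^\gamma\partial^\alpha f\|_0\le k^{Ck}\|f\|_k$. Expanding $\langle P^{2k}f,f\rangle$ gives conversely $\|f\|_k\le k^{Ck}\max\|x^\gamma\partial^\alpha f\|_0$. The Leibniz rule then yields $C_k=k^{Ck}$.
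\end{proof}

We fix an integer $n_0>d$ such that
\begin{equation}\label{n0}
\|\jx^3W^2f\|_{L^\infty}\le C\|f\|_{n_0},
\end{equation}
and we set $k_0=2n_0+2$. For $U=(v,\partial_tv)$ we write $|U|_k=(\|v\|_{k+1}^2+\|\partial_tv\|_k^2)^{1/2}$.

\subsection{Statement of the main theorems}

Let $L(x,Y)$ be a real smooth function of $x\in\R^d$ and of $Y=(v,\xi_0,\dots,\xi_d)$ near $0\in\R^{d+2}$. We assume that all its derivatives are bounded and that $L=O(|Y|^3)$. Write $\partial=(\partial_0,\dots,\partial_d)$ with $\partial_0=\partial_t$, and from now on $Y=(v,\partial v)$. We consider the Euler-Lagrange equation
\begin{equation}\label{KG}
\left\{\begin{aligned}
(\partial_t^2-\Delta+V+m^2)v&=L_v(x,Y)-\sum_{\nu=0}^d\partial_\nu\big[L_{\xi_\nu}(x,Y)\big],\\
(v,\partial_tv)|_{t=0}&=\epsilon(v_0,v_1),
\end{aligned}\right.
\end{equation}
with real data. The equation of \cite{Z} corresponds to $V=|x|^2$ and $L=\int_0^vF$. The Born-Infeld nonlinearity corresponds to $L=1-\sqrt{1-X}-X/2$ with $X=(\partial_tv)^2-|\nabla v|^2$.

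\begin{thm}\label{main}
Assume (\ref{V}). There is a set $\mathcal N\subset\R_+^*$ of Hausdorff dimension zero, depending only on $V$, with the following property. Let $m\in\R_+^*\setminus\mathcal N$, let $L$ be as above and let $\sigma\ge k_0$ be an integer. There is $C_0>0$ and, for every $r\ge1$ and every integer $k\ge C_0r^3$, there are $\epsilon_0,C>0$ such that for $0<\epsilon<\epsilon_0$ and $|(v_0,v_1)|_k\le1$, problem (\ref{KG}) has a unique solution
\[
v\in C^0([-T,T],\Hs^{k+1})\cap C^1([-T,T],\Hs^k),\qquad T=\epsilon^{-r}.
\]
On this interval $|U(t)|_\sigma\le C_0\epsilon$ and $|U(t)|_k\le C\epsilon\langle t\rangle^{k/\theta}$.
\end{thm}

We say that we are in the \emph{analytic case} if $V$ is a positive definite quadratic form and $L$ extends to a bounded holomorphic function on $\{|\mathrm{Im}\,x|<\eta,\ |Y|<\eta\}$ for some $\eta>0$. Any $L$ that is analytic and independent of $x$ qualifies.

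\begin{thm}\label{main2}
In the analytic case, let $m\in\R_+^*\setminus\mathcal N$, $\sigma\ge k_0$, $\gamma<4/3$ and $A>0$. There are $\epsilon_0,C>0$ such that, if $0<\epsilon<\epsilon_0$ and $|(v_0,v_1)|_k\le Ak^{Ak}$ for all integers $k\ge1$, problem (\ref{KG}) has a unique solution
\[
v\in C^0([-T,T],\Hs^{\sigma+1})\cap C^1([-T,T],\Hs^\sigma),\qquad T=\exp(|\log\epsilon|^\gamma).
\]
On this interval $|U(t)|_\sigma\le C\epsilon$.
\end{thm}

The class of nonlinearities is invariant under $t\to-t$, so we only consider $t\ge0$.

\subsection{Polynomial growth of Sobolev norms}\label{sub-growth}

In this subsection $m>0$ is arbitrary. Set $\Lambda=(-\Delta+V+m^2)^{1/2}$. For small $Y$ we solve (\ref{KG}) for $\partial_t^2v$ and get
\begin{equation}\label{KG2}
\partial_t^2v+\Lambda^2v=a^{i\nu}(x,Y)\partial_i\partial_\nu v+W^2b(x,Y),
\end{equation}
with summation over $1\le i\le d$ and $0\le\nu\le d$. Here $a^{ij}=a^{ji}$, $a=O(|Y|)$, $b=O(|Y|^2)$, and $a,b$ have bounded derivatives.

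For $C_0^\infty$ data, $V$ may be cut off outside a large light cone, and the classical theory \cite[Section 6.4]{Ho} applies. It gives a smooth solution, compactly supported in $x$, which continues as long as $Y$ stays small and $\partial Y$ stays bounded. This is the case as long as $|U|_{k_0}$ stays small. Until the last step of the proof we only consider such solutions.

\begin{pro}\label{growth}
For every integer $k\ge1$ there are $\rho_k,C>0$ such that, if $|U|_{k_0}\le\rho_k$ on $[0,T]$, then
\[
|U(t)|_k\le C\big(|U(0)|_k+t^{k/\theta}|U(0)|_0\big),\qquad 0\le t\le T .
\]
\end{pro}

The proof uses two lemmas. Set $\psi=\jx^{-3}$.

\begin{lem}\label{mor}
Let $a^{i\nu}(t,x)$ be real and smooth, with $a^{ij}=a^{ji}$ and $|a|+|\partial a|\le\rho\psi$. Let $w$ be a real smooth solution, compactly supported in $x$, of
\begin{equation}\label{lin}
\partial_t^2w+\Lambda^2w=a^{i\nu}\partial_i\partial_\nu w+f .
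\end{equation}
If $\rho$ is small, there is a quadratic form $\mathcal E(w)\asymp\|w\|_1^2+\|\partial_tw\|_0^2$ such that
\[
\frac d{dt}\mathcal E(w)+c\int\psi|\partial w|^2\le C\|w\|_1^{2-\theta}\|w\|_0^\theta+C\int|f|(|\partial w|+|w|).
\]
\end{lem}

\begin{proof}
Write $\simeq$ for equality modulo $O\big(\rho\int\psi(|\partial w|^2+w^2)\big)$. Multiplying (\ref{lin}) by $w_t=\partial_tw$, we get
\begin{equation}\label{E0}
\frac d{dt}\mathcal E_0\simeq\int fw_t,\qquad
\mathcal E_0=\frac12\int\big(w_t^2+|\nabla w|^2+(V+m^2)w^2+a^{ij}\partial_iw\,\partial_jw\big).
\end{equation}
Set $g=x/\jx$, $h=\frac12(\mathrm{div}\,g-\psi)$ and $\mathcal Aw=g\cdot\nabla w+hw$. Integrating by parts,
\[
\begin{split}
\frac d{dt}\int w_t\mathcal Aw={}&-\int\Big(\tfrac12\psi w_t^2+\partial_ig_j\,\partial_iw\,\partial_jw-\tfrac12\psi|\nabla w|^2\Big)\\
&+\frac12\int\big(\Delta h+g\cdot\nabla V+\psi(V+m^2)\big)w^2+\int(a^{i\nu}\partial_i\partial_\nu w+f)\mathcal Aw .
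\end{split}
\]
The matrix $(\partial_ig_j)$ is at least $\psi I$, so the first line is at most $-\frac12\int\psi|\partial w|^2$. By (\ref{V}) and (\ref{W}), the coefficient of $w^2$ is $O(W^{2-\theta})$. The corresponding term is therefore at most $C\|Ww\|_0^{2-\theta}\|w\|_0^\theta$.

For the terms containing $a$, we integrate by parts again:
\[
\int a^{i\nu}\partial_i\partial_\nu w\;hw\simeq0,\qquad
\int a^{ij}\partial_i\partial_jw\;g\cdot\nabla w\simeq-\frac12\int a^{ij}g\cdot\nabla(\partial_iw\,\partial_jw)\simeq0 .
\]
Two integrations by parts give $\int a^{i0}\partial_iw_t\;g\cdot\nabla w\simeq\int a^{i0}\partial_iw\;g\cdot\nabla w_t$. Hence both integrals are $\simeq\frac12\frac d{dt}\int a^{i0}\partial_iw\;g\cdot\nabla w$. We take
\[
\mathcal E=\mathcal E_0+\eta\int\Big(w_t\mathcal Aw-\frac12a^{i0}\partial_iw\;g\cdot\nabla w\Big),
\]
where $\eta>0$ is fixed so small that $\mathcal E\asymp\mathcal E_0$. For $\rho\ll\eta$, the errors in $|\partial w|^2$ are absorbed by $\frac\eta2\int\psi|\partial w|^2$. Those in $w^2$ are bounded by $C\|w\|_0^2$.
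\end{proof}

Define the local energy $\mathcal L_k$ by $\mathcal L_k^2=\sum_{\Gamma\in\mathcal D_k}\int\psi|\partial\Gamma v|^2$. Note that $\mathcal L_k\le C|U|_k$.

\begin{lem}\label{prod}
Let $k\ge1$, $n\ge2$ and $|U|_{k_0}\le\rho\le1$. Assume that $j+|\gamma_l|\le k$ for every $l$, and that $j+\sum_l|\gamma_l|\le k+1$. Then
\[
\Big\|\psi^{-1/2}W^{j+2}\prod_{l=1}^n|\partial_x^{\gamma_l}Y|\Big\|_0\le C\rho\,(\mathcal L_k+|U|_{k-1}).
\]
\end{lem}

\begin{proof}
We may assume $|\gamma_1|\ge|\gamma_2|\ge\cdots$. Suppose first $|\gamma_2|\le n_0+2$. By (\ref{n0}), each factor with $l\ge2$ is bounded by $C\rho\psi W^{-2}$. The left hand side is then at most $C\rho\|\psi^{1/2}\Gamma Y\|_0$, with $\Gamma=W^j\partial^{\gamma_1}\in\mathcal D_k$. Since $\Gamma Y=(0,\partial\Gamma v)+O(W^j|\partial^{\gamma_1}v|)$, the claim follows.

Suppose now $|\gamma_2|>n_0+2$. By (\ref{n0}), the left hand side is at most $C|U|_{j+|\gamma_1|}\prod_{l\ge2}|U|_{n_0+|\gamma_l|}$. The factors with $|\gamma_l|\le2$ are at most $\rho$. For $p,p'\ge n_0+2$, log-convexity gives
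\[
|U|_p|U|_{p'}\le|U|_{n_0+2}|U|_{p+p'-n_0-2}\le\rho\,|U|_{p+p'-n_0-2}.
\]
Applying this to the remaining factors, we bound the product by $\rho^{n-1}|U|_p$, where
\[
p=j+|\gamma_1|+\sum_{l\ge2}(|\gamma_l|-2)_+\le k-1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of proposition \ref{growth}]
Let $\rho=\rho_k$, to be chosen. By (\ref{n0}) and (\ref{KG2}) we have $|Y|+|\partial Y|\le C\rho\psi$, so lemma \ref{mor} applies to the coefficients $a^{i\nu}(x,Y)$. For $\Gamma=W^j\partial^\alpha\in\mathcal D_k$, the function $w=\Gamma v$ solves (\ref{lin}) with
\[
f=[P^2,\Gamma]v+f_\Gamma,\qquad f_\Gamma=[\Gamma,a^{i\nu}\partial_i\partial_\nu]v+\Gamma(W^2b).
\]
Recall that $\partial_\nu v$ is a component of $Y$, and that $a=O(|Y|)$, $b=O(|Y|^2)$. By the chain rule, $f_\Gamma$ is a sum of terms bounded by $CW^{j+2}\prod_{l=1}^n|\partial_x^{\gamma_l}Y|$, with $n\ge2$, $|\gamma_l|\le|\alpha|$ and $\sum|\gamma_l|\le|\alpha|+1$. Lemma \ref{prod} gives
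\[
\int|f_\Gamma|(|\partial w|+|w|)\le C\rho\,(\mathcal L_k+|U|_{k-1})^2 .
\]
We treat $[P^2,\Gamma]v$ by lemma \ref{sob} (ii), and we note that $\|w\|_0\le C|U|_{k-1}$. Set $E_k=\sum_{\Gamma\in\mathcal D_k}\mathcal E(\Gamma v)\asymp|U|_k^2$. Then
\[
\frac d{dt}E_k+c\,\mathcal L_k^2\le C|U|_k^{2-\theta}|U|_{k-1}^\theta+C\rho\,\mathcal L_k^2 .
\]
We choose $\rho$ so that the last term is absorbed.

The energy $\int\big[\frac12(|\partial v|^2+(V+m^2)v^2)+\partial_tv\,L_{\xi_0}-L\big]$ is conserved and comparable to $|U|_0^2$. Together with $|U|_{k-1}\le|U|_k^{1-1/k}|U|_0^{1/k}$, this gives
\[
\frac d{dt}E_k\le CE_k^{1-\theta/(2k)}|U(0)|_0^{\theta/k}.
\]
Integrating, we obtain the proposition.
\end{proof}

\section{Long time existence}\label{sec-long}

\subsection{Multilinear forms and their brackets}

Given $M\ge3$, let $\Pi$ be the orthogonal projector onto $E=\mathrm{span}\{\phi_j;\ \mu_j\le M\}$. We write $u=\sum u_j\phi_j$, $u_j^+=u_j$ and $u_j^-=\bar u_j$. A polynomial in $(u,\bar u)$ extends to $E\times E$ by treating $u^+$ and $u^-$ as independent. On $E\times E$ we use the norms given by $\|u\|_s^2=\frac12(\|u^+\|_s^2+\|u^-\|_s^2)$. We set
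\[
X_F=(-i\partial_{u^-}F,\ i\partial_{u^+}F),\qquad\{F,\chi\}=dF\cdot X_\chi .
\]
For $F$ homogeneous of degree $q\ge3$, let $\widetilde F$ be the associated symmetric $q$-linear form.

\begin{defn}
For $s\ge1$ and $\tau\in\{0,1\}$, we denote by $\|F\|_{s,\tau}$ the best constant in
\[
|\widetilde F(w_1,\dots,w_q)|\le\|F\|_{s,\tau}\|w_1\|_{\tau-s}\prod_{i\ge2}\|w_i\|_s .
\]
\end{defn}

We have $X_F(u)=q\widetilde X_F(u,\dots,u)$, where $\widetilde X_F$ is a multilinear map from $(\Hs^s)^{q-1}$ to $\Hs^{s-\tau}$ of norm at most $\|F\|_{s,\tau}$. Thus $\tau$ is the number of derivatives lost by the vector field.

\begin{lem}\label{bracket}
Let $\chi$ and $F$ be homogeneous of degrees $q$ and $q'$. For $|t|\le s$,
\begin{equation}\label{interp}
|\widetilde\chi(w_1,\dots,w_q)|\le\|\chi\|_{s,0}\|w_1\|_{-t}\|w_2\|_t\prod_{i\ge3}\|w_i\|_s .
\end{equation}
Moreover $\|\{F,\chi\}\|_{s,1}\le qq'\|F\|_{s,1}\|\chi\|_{s,0}$.
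\end{lem}

\begin{proof}
Inequality (\ref{interp}) holds for $t=s$ by definition and for $t=-s$ by symmetry. The three lines theorem gives the other values of $t$. The form associated with $\{F,\chi\}$ is $qq'$ times the symmetrization of
\[
\widetilde F\big(w_1,\dots,w_{q'-1},\widetilde X_\chi(w'_1,\dots,w'_{q-1})\big)
=-\widetilde\chi\big(w'_1,\dots,w'_{q-1},\widetilde X_F(w_1,\dots,w_{q'-1})\big).
\]
If the argument measured in $\Hs^{1-s}$ is one of the $w_i$, we use the left hand side. If it is one of the $w'_i$, we use the right hand side and (\ref{interp}) with $t=s-1$.
\end{proof}

\subsection{Hamiltonian form of the equation}

Set $p=\partial_tv+L_{\xi_0}(x,Y)$. For small $Y$ this relation determines $\partial_tv$ in terms of $x$ and $Y'=(v,p,\nabla v)$. By the Legendre transform, (\ref{KG}) is the Hamiltonian system of
\[
H=\frac12\|p\|_0^2+\frac12\|\Lambda v\|_0^2+\int G(x,Y')\,dx,\qquad G=-L-\tfrac12L_{\xi_0}^2 .
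\]
The function $G$ has bounded derivatives and is $O(|Y'|^3)$. In the analytic case it is bounded and holomorphic on a domain of the same type as for $L$.

With $u=(\Lambda^{1/2}v+i\Lambda^{-1/2}p)/\sqrt2$, the equation becomes $\dot u=X_H(u)$. The Taylor expansion of $G$ gives, for every $R\ge3$,
\[
H=H_2+\sum_{q=3}^RH_q+H_{>R},\qquad H_2=\sum_j\omega_j|u_j|^2,\quad\omega_j=\sqrt{\mu_j^2-1+m^2}\asymp\mu_j .
\]
Lemma \ref{prod} gives $\|p-\partial_tv\|_k\le C_k|U|_{k_0}|U|_k$. After decreasing $\rho_k$ we therefore have
\begin{equation}\label{equiv}
\|u\|_{k+1/2}\asymp|U|_k\qquad\text{if }|U|_{k_0}\le\rho_k,
\end{equation}
with constants independent of $k$. We set $s_0=k_0+\frac12$.

\begin{lem}\label{K}
For integers $R\ge3$ and $k\ge k_0$ there is $K=K(R,k)\ge1$ such that:

(i) $\|H_q\|_{k'+1/2,1}\le K^{q-2}$ for $3\le q\le R$ and all integers $k_0\le k'\le k$, on the whole space and hence on every $E$;

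(ii) $\|X_{H_{>R}}(u)\|_0\le(K\|u\|_{s_0})^R$ if $K\|u\|_{s_0}\le1$;

(iii) $\|u\|_{k+1/2}\le C|U|_k$ if $K|U|_k\le1$, with $C$ independent of $R$ and $k$.

In the analytic case one may take $K=k^{Ck}$.
\end{lem}

\begin{proof}
The form $\widetilde H_q(w_1,\dots,w_q)$ is a sum of at most $(d+2)^q$ integrals $\int g(x)f_1\cdots f_q\,dx$. Here $g$ is a Taylor coefficient of $G$, and $f_i$ is a component of the vector $Y'$ associated with $w_i$. With $s=k'+\frac12$, lemma \ref{sob} and duality give
\[
\|f_i\|_{k'}\le CC_{k'}\|w_i\|_s,\qquad\|f_1\|_{-k'}\le C C_{k'}\|w_1\|_{1-s}.
\]
Estimating $gf_2\cdots f_q$ in the algebra $\Hs^{k'}$, we get (i).

Let $G_{>R}$ be the Taylor remainder of $G$. Then $\|\partial_{Y'}G_{>R}(x,Y')\|_1\le C_R\|Y'\|_{L^\infty}^{R-1}\|Y'\|_1$. The vector $Y'$ associated with a test function $w$ has $\Hs^{-1}$ norm at most $C\|w\|_0$. This gives (ii). Statement (iii) follows from (\ref{equiv}).

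In the analytic case, Cauchy's inequalities give $|\partial^\alpha g|\le C^{q+|\alpha|}\alpha!$ and $C_R\le C^R$, while $C_k=k^{Ck}$. So (i) and (ii) hold with $K=k^{Ck}$. Summing the Taylor series of $L_{\xi_0}$ in $\Hs^k$, we get $\|p-\partial_tv\|_k\le k^{Ck}|U|_k^2$ when $|U|_k\le k^{-Ck}$, whence (iii).
\end{proof}

\subsection{Bounds for the small divisors}

We put $j$ and $j+1$ in the same \emph{cluster} when $\mu_{j+1}^2-\mu_j^2<j^{-2}$. Clusters are finite intervals of integers, on which $\mu_j^2$ varies by less than $2$. If $j<j'$ lie in different clusters, then $\mu_{j'}^2-\mu_j^2\ge j'^{-2}$.

To a monomial $u_{j_1}^{\varsigma_1}\cdots u_{j_q}^{\varsigma_q}$, with $\varsigma_i=\pm1$, we associate the divisor $\Omega=\sum_i\varsigma_i\omega_{j_i}$. The monomial is \emph{balanced} if $\sum_{i;\,j_i\in\mathcal C}\varsigma_i=0$ for every cluster $\mathcal C$. The next proposition is a version of the non-resonance estimate of Delort and Szeftel \cite{DS} (see also \cite{BBGI}), with an explicit dependence on $q$.

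\begin{pro}\label{div}
There is a set $\mathcal N\subset\R_+^*$ of Hausdorff dimension zero such that, for every $m\in\R_+^*\setminus\mathcal N$, there is $A>0$ for which all unbalanced monomials of all degrees $q\ge3$ satisfy
\[
|\Omega|\ge(q\ell)^{-Aq^2},\qquad\ell=\max_ij_i .
\]
\end{pro}

\begin{proof}
We view $\Omega$ as a function of $\tau=m^2$ in a compact interval $J\subset\R_+^*$. Constants depend only on $V$ and $J$. Set $h=q\ell\ge3$, and fix a cluster $\mathcal C$ with $\sum_{j_i\in\mathcal C}\varsigma_i\ne0$.

By (\ref{Weyl}), the points $y_i=\omega_{j_i}^{-2}$ lie in $[h^{-C},C]$. Let $I$ be the convex hull of those with $j_i\in\mathcal C$. The other points are at distance at least $h^{-C}$ from $I$. We may thus surround $I$ by a contour of bounded length in $\{\mathrm{Re}\,\zeta>0\}$, which leaves the other points outside and stays at distance at least $h^{-C}$ from all the $y_i$. Consider Newton's interpolation polynomial
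\[
Q(y)=\sum_{n=1}^q\Big(\frac1{2\pi i}\oint\frac{\zeta^{1/2}\,d\zeta}{\prod_{l\le n}(\zeta-y_l)}\Big)\prod_{l<n}(y-y_l)=\sum_{n=0}^{q-1}Q_ny^n .
\]
It satisfies $Q(y_i)=\omega_{j_i}^{-1}$ if $j_i\in\mathcal C$, and $Q(y_i)=0$ otherwise. Moreover $|Q_n|\le h^{Cq}$. On the other hand $\partial_\tau^n\Omega=c_n\sum_i\varsigma_i\omega_{j_i}y_i^n$, with $\frac14\le|c_n|\le n!$. Therefore
\[
1\le\Big|\sum_i\varsigma_i\omega_{j_i}Q(y_i)\Big|\le h^{Cq}\max_{0\le n<q}|\partial_\tau^n\Omega|\qquad\text{on }J .
\]
The derivatives of $\Omega$ of order at most $q$ are bounded by $h^{Cq}$. So $J$ is a union of at most $h^{Cq}$ intervals, on each of which $|\partial_\tau^n\Omega|\ge\kappa=h^{-Cq}$ for some fixed $n<q$.

Let $\eta=h^{-Aq^2}$, with $A$ so large that $\eta<\kappa$. On such an interval, the set $\{|\Omega|<\eta\}$ is empty if $n=0$. If $n\ge1$, it has at most $2n+1$ components, by Rolle's theorem. On a component of length $l$, the $n$-th finite difference of step $l/n$ gives $\kappa(l/n)^n\le2^n\eta$. Hence $l\le2q(\eta/\kappa)^{1/q}\le h^{C-Aq}$.

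There are at most $h^q$ monomials with given $q$ and $\ell$. The values of $\tau\in J$ for which the stated bound fails are thus covered by intervals whose lengths, raised to a power $\alpha>0$, have a sum at most
\[
\sum_{q\ge3}\sum_{\ell\ge1}(q\ell)^{Cq+\alpha(C-Aq)} .
\]
This tends to $0$ as $A\to\infty$, for every $\alpha>0$. So the set of those $m$ for which no $A$ is suitable has Hausdorff dimension zero.
\end{proof}

\subsection{The normal form}

From now on $m\notin\mathcal N$. Let $N\ge1$, $M\ge3$, $R\ge3$, and set $\Theta=RN\log M\ge3$. An index is \emph{low} if its cluster meets $\{j;\ \mu_j\le N\}$, and \emph{high} otherwise. Low indices satisfy $\mu_j\le2N$, and high ones satisfy $\mu_j>N$.

\begin{defn}
A monomial is \emph{removable} in the following two cases:
\begin{itemize}
\item it has no high index and is unbalanced;
\item it has at least one high index, and all its high indices carry the same sign.
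\end{itemize}
\end{defn}

Removable monomials are unbalanced. The point of the next lemma is that $\chi$ gains one derivative over $F$, at a cost that is only logarithmic in $M$.

\begin{lem}\label{hom}
Let $F$ be a real homogeneous polynomial on $E$ of degree $q\in[3,R]$, and let $F^\circ$ be the sum of its removable monomials. There is a real homogeneous polynomial $\chi$ with $\{H_2,\chi\}=-F^\circ$ such that, for every $s\ge1$,
\[
\|F^\circ\|_{s,1}+\|\chi\|_{s,0}\le\Theta^{Cq^2}\|F\|_{s,1}.
\]
The constant $C$ depends only on $V$ and $m$.
\end{lem}

\begin{proof}
We obtain $\chi$ by multiplying each monomial of $F^\circ$ by $i/\Omega$. Let $\omega_{\rm low}$ be the largest low frequency, or $0$ if there is none. Take $N_1=C'RN$, with $C'\ge2$ so large that $\omega_j\ge2R\,\omega_{\rm low}$ whenever $\mu_j>N_1$. We split the indices of $E$ into blocks: singletons for $\mu_j\le N_1$, and dyadic blocks $\{2^lN_1<\mu_j\le2^{l+1}N_1\}$ beyond. By (\ref{Weyl}), there are at most $\Theta^C$ blocks.

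Choosing a block and a sign in each argument splits $\widetilde F$ into at most $\Theta^{Cq}$ pieces. Each piece satisfies the same bound as $\widetilde F$, because coordinate projections are contractions of every $\Hs^t$. Each piece consists either entirely of removable monomials or of none. This proves the bound for $F^\circ$. It remains to divide a removable piece by $\Omega$.

If all its blocks are singletons, proposition \ref{div} and (\ref{Weyl}) give $|\Omega|\ge\Theta^{-Cq^2}$. We conclude using $\|w_1\|_{1-s}\le N_1\|w_1\|_{-s}$ for $w_1$ in such a block.

Suppose now that the piece contains a dyadic block, and that its high indices carry the sign $+$, the other case being symmetric. Let $\underline\omega_i$ be the smallest frequency of the $i$-th block, and $\underline\Omega=\sum_i\varsigma_i\underline\omega_i$. By the choice of $N_1$ we have $\underline\Omega\ge\frac12\max_i\underline\omega_i$. Hence $\mu_j\le C\underline\Omega$ on all the blocks of the piece. Since low blocks are singletons,
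\[
\frac1\Omega=\int_0^\infty e^{-t\underline\Omega}\prod_{i=1}^qe^{-t(\omega_{j_i}-\underline\omega_i)}\,dt .
\]
Each factor of the product is a contraction acting on one argument. So division by $\Omega$ multiplies the bound of the piece by at most $\underline\Omega^{-1}$. We conclude using $\|w_1\|_{1-s}\le C\underline\Omega\|w_1\|_{-s}$ on the first block.
\end{proof}

Let $H^E$ be the restriction of $H_2+\sum_{q=3}^RH_q$ to $E$.

\begin{pro}\label{NF}
There are absolute constants $c_*,C_*>0$, a constant $A_0\ge1$ depending only on $V$ and $m$, and a symplectic change of variables $\Phi$ near $0\in E$, with the following property. Let $s\ge1$ and $K\ge1$ be such that $\|H_q\|_{s,1}\le K^{q-2}$ for $3\le q\le R$, and set $B=K\Theta^{A_0R^2}$. Then $\Phi^{\pm1}$ are defined on the ball $B\|u\|_s\le c_*$, where
\begin{equation}\label{Phi}
\|\Phi^{\pm1}(u)-u\|_s\le C_*B\|u\|_s^2\le\|u\|_s,\qquad\|d\Phi^{\pm1}(u)\|_{L^2\to L^2}\le2,
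\end{equation}
and
\[
H^E\circ\Phi=H_2+\sum_{q\ge3}Z_q,\qquad\|Z_q\|_{s,1}\le B^{q-2}.
\]
Here $Z_q$ is homogeneous of degree $q$, and contains no removable monomial if $q\le R$.
\end{pro}

\begin{proof}
We argue by induction on $q=3,\dots,R$, starting from $B_3=K$. Suppose that the current Hamiltonian has the Taylor series $H_2+\sum_{n\ge3}F_n$, with $\|F_n\|_{s,1}\le B_q^{n-2}$, and with $F_n^\circ=0$ for $n<q$. Let $\chi_q$ be given by lemma \ref{hom} for $F_q$, and let $\Phi_q$ be its time one flow. Set $b=\Theta^{3Cq}B_q$. Since $q^2\le3q(q-2)$, both $\|\chi_q\|_{s,0}$ and $\|F_q^\circ\|_{s,1}$ are at most $b^{q-2}$.

With $\mathrm{ad}=\{\cdot,\chi_q\}$, the Taylor series of the Hamiltonian composed with $\Phi_q$ is
\[
H_2+\sum_{n\ge3}\sum_{l\ge0}\frac{\mathrm{ad}^lF_n}{l!}-\sum_{l\ge0}\frac{\mathrm{ad}^lF_q^\circ}{(l+1)!}.
\]
The terms of degree less than $q$ are unchanged, and the term of degree $q$ is $F_q-F_q^\circ$. By lemma \ref{bracket}, a term of degree $n'$ containing $l$ brackets has norm at most
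\[
\frac{(qn')^l}{l!}\,b^{n'-2}\le(3e)^{n'}b^{n'-2},
\]
because $q^l\le3^{l(q-2)}\le3^{n'}$. There are at most $2n'$ terms of degree $n'$, so we may take $B_{q+1}=(6e)^3b$. Thus $B_{R+1}\le K\Theta^{A_0R^2}=B$ for a suitable $A_0$.

Set $\Phi=\Phi_3\circ\dots\circ\Phi_R$, which does not depend on $s$ or $K$. By (\ref{interp}) with $t=0$ for the second bound,
\[
\|X_{\chi_q}(u)\|_s\le qB^{q-2}\|u\|_s^{q-1},\qquad\|dX_{\chi_q}(u)\|_{L^2\to L^2}\le q^2(B\|u\|_s)^{q-2}.
\]
These bounds are summable in $q$ when $B\|u\|_s\le2c_*$ and $c_*$ is small. Integrating the flows gives (\ref{Phi}). The same argument applies on the complex ball of $E\times E$. So $H^E\circ\Phi$ is holomorphic there, and equals the sum of its Taylor series.
\end{proof}

\subsection{Energy control and proof of the main theorems}

Given $\sigma$, we set
\[
k_1=\max(\sigma,4k_0+2),\qquad k_2=k_1+1,\qquad s_1=k_1+\tfrac12,\qquad s_2=k_2+\tfrac12 .
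\]
Note that $s_1\ge4s_0$. In the next proposition and its proof, constants may depend on $V,L,m,\sigma$, but not on $R,k,\epsilon$.

\begin{pro}\label{key}
There are $A_1,C_1,\epsilon_1>0$ with the following property. Let $R\ge8s_2$ and $k\ge A_1R^3$ be integers, and let $0<\epsilon\le\epsilon_1$ satisfy
\begin{equation}\label{cond}
K(R,k)\,(R|\log\epsilon|)^{A_1R^2}\le\epsilon^{-1/16}.
\end{equation}
Assume that $U(0)$ is in $C_0^\infty$, with $|U(0)|_{k_2}\le\epsilon$ and $|U(0)|_k\le\epsilon^{4/5}$. Then the solution exists up to the time $T=\epsilon^{-\theta R/(8s_2^2)}$, and $|U(t)|_{k_1}\le C_1\epsilon$ on $[0,T]$.
\end{pro}

\begin{proof}
By a continuity argument, it is enough to prove the bound on an interval $[0,T']\subset[0,T]$ on which $|U|_{k_1}\le\epsilon^{4/5}$. Set $s=k+\frac12$. By (\ref{equiv}) and lemma \ref{K} (iii), for small $\epsilon_1$,
\[
\|u(t)\|_{s_1}\le\epsilon^{3/4}\ \text{ on }[0,T'],\qquad\|u(0)\|_{s_2}\le C\epsilon,\qquad\|u(0)\|_s\le\epsilon^{3/4}.
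\]

\paragraph{(i) Choice of the parameters.}
We take $A_1=4A_0$ and
\[
\delta=\epsilon^{R/4},\qquad N=\delta^{-1/s},\qquad M=\epsilon^{-R}.
\]
Then $N^{A_0R^2}\le\epsilon^{-1/16}$. Using (\ref{cond}) and $R\ge8s_2\ge16$, we get
\begin{equation}\label{par}
B\le\epsilon^{-1/8},\qquad N^{2s_2}\le\epsilon^{-1},\qquad\delta\le\epsilon^4,\qquad T\le\delta^{-1/8}.
\end{equation}
By lemma \ref{K} (i), proposition \ref{NF} applies to each of the indices $s_0,s_1,s_2,s$, with the same $\Phi$ and $B$.

\paragraph{(ii) The equation in the new variables.}
We have $\|u-\Pi u\|_{s_0}\le M^{-1}\|u\|_{s_1}\le\epsilon^R$. Lemma \ref{K} (i) and (ii) then give
\[
\|\partial_t\Pi u-X_{H^E}(\Pi u)\|_0\le C\|u-\Pi u\|_{s_0}+(K\epsilon^{3/4})^R\le C\delta^2 .
\]
Set $\zeta=\Phi^{-1}(\Pi u)=y+z$, where $y$ and $z$ are the low and high parts. By (\ref{Phi}), $\|\zeta\|_{s_1}\le2\epsilon^{3/4}$, so that $B\|\zeta\|_{s_1}\le2\epsilon^{5/8}$. Hence
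\[
\sum_{q>R}\|X_{Z_q}(\zeta)\|_0\le\sum_{q>R}q(2\epsilon^{5/8})^{q-1}\le C\delta^2 .
\]
Since $\Phi$ is symplectic and $d\Phi^{-1}$ is bounded on $L^2$, we obtain
\begin{equation}\label{zeta}
\dot\zeta=X_{H_2+Z}(\zeta)+\mathsf r,\qquad Z=\sum_{q=3}^RZ_q,\qquad\|\mathsf r\|_0\le C\delta^2 .
\end{equation}
Write $Z_q=\sum_nZ_{q,n}$, where $Z_{q,n}=\binom qn\widetilde Z_q(y,\dots,y,z,\dots,z)$ has degree $n$ in $z$. For $q\le R$, the absence of removable monomials implies three facts:
\begin{itemize}
\item $Z_{q,0}$ is a sum of balanced monomials;
\item $Z_{q,1}=0$;
\item every monomial of $Z_{q,2}$ contains one high mode of each sign.
\end{itemize}

\paragraph{(iii) The high modes.}
The function $\|z\|_0^2$ Poisson commutes with $H_2$, $Z_{q,0}$ and $Z_{q,2}$. Its flow is $z\to e^{-it}z$, so
\[
|\{\|z\|_0^2,Z\}|\le\sum_qq2^qB^{q-2}\|\zeta\|_{s_0}^{q-3}\|z\|_{s_0}^3\le CB\|z\|_{s_0}^3 .
\]
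As $s_1\ge4s_0$, we have $\|z\|_{s_0}\le\|z\|_0^{3/4}\|z\|_{s_1}^{1/4}$. Moreover $B\|z\|_{s_1}^{3/4}\le1$ by (\ref{par}). Therefore (\ref{zeta}) gives
\[
\frac d{dt}\|z\|_0^2\le C\|z\|_0^{9/4}+C\delta^2\|z\|_0 .
\]
Initially $\|z(0)\|_0\le N^{-s}\|\zeta(0)\|_s\le2\epsilon^{3/4}\delta\le\delta/2$. As long as $\|z\|_0\le\delta$, the total increase of $\|z\|_0^2$ is at most $CT\delta^{9/4}\le C\delta^{2+1/8}<\delta^2/2$. Consequently
\begin{equation}\label{z}
\|z\|_0\le\delta,\qquad\|z\|_{s_0}\le\delta^{3/4}\qquad\text{on }[0,T'].
\end{equation}

\paragraph{(iv) The low modes.}
For a cluster $\mathcal C$, set $J_{\mathcal C}(u)=\sum_{j\in\mathcal C}|u_j|^2$ and $\mu_{\mathcal C}=\min_{j\in\mathcal C}\mu_j$. The function
\[
\mathcal J=\sum_{\mathcal C}\mu_{\mathcal C}^{2s_2}J_{\mathcal C}(y)\asymp\|y\|_{s_2}^2
\]
commutes with $H_2$ and with $Z_{q,0}$. Its vector field is diagonal, with norm at most $CN^{2s_2}$. All the other terms of $Z$ are at least quadratic in $z$. By (\ref{zeta}), (\ref{z}) and (\ref{par}),
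\[
\Big|\frac{d\mathcal J}{dt}\Big|\le CN^{2s_2}\big(\|z\|_{s_0}^2+\delta^2\big)\le C\epsilon^{-1}\delta^{3/2}.
\]
So $\mathcal J$ varies by at most $C\epsilon^{-1}\delta^{11/8}\le C\epsilon^4$ on $[0,T']$. Since $\|\zeta(0)\|_{s_2}\le C\epsilon$, we get $\|y\|_{s_2}\le C\epsilon$. By (\ref{Phi}) and (\ref{z}),
\begin{equation}\label{close}
\|\Phi(y)\|_{s_2}\le C\epsilon,\qquad\|u-\Phi(y)\|_0\le\|u-\Pi u\|_0+2\|z\|_0\le3\delta .
\end{equation}

\paragraph{(v) Conclusion.}
Proposition \ref{growth}, applied with the index $k_2$, and (\ref{equiv}) give $\|u\|_{s_2}\le CT^{s_2/\theta}$. The same bound holds for $u-\Phi(y)$. Interpolating with (\ref{close}), and using $s_1=s_2-1$, we find
\[
\|u-\Phi(y)\|_{s_1}\le C\big(\delta\,T^{s_2^2/\theta}\big)^{1/s_2}=C\epsilon^{R/(8s_2)}\le C\epsilon .
\]
Hence $\|u\|_{s_1}\le C\epsilon$, and $|U|_{k_1}\le C_1\epsilon$ by (\ref{equiv}). For small $\epsilon_1$ this improves the assumed bound $\epsilon^{4/5}$, which completes the proof.
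\end{proof}

\begin{rem}
The actions of the clusters are almost conserved. Indeed, step (iv) applies to any sum $\sum_{\mathcal C}\pm J_{\mathcal C}(y)$, and $\|u-y\|_0\le3\delta+CB\epsilon^2\le C\epsilon^{15/8}$. Therefore $\sum_{\mathcal C}|J_{\mathcal C}(u(t))-J_{\mathcal C}(u(0))|\le C\epsilon^{23/8}$ on $[0,T]$. For $V=|x|^2$, the clusters are the eigenspaces of the harmonic oscillator.
\end{rem}

\begin{proof}[Proof of theorems \ref{main} and \ref{main2}]
For theorem \ref{main}, take $R=\lceil8s_2^2r/\theta\rceil$, and take $C_0\ge C_1$ so large that $C_0r^3\ge A_1R^3$ for all $r\ge1$. With $R$ and $k$ fixed, (\ref{cond}) holds for small $\epsilon$. For $C_0^\infty$ data, proposition \ref{key} gives existence up to the time $\epsilon^{-r}$ and the bound on $|U|_\sigma$. Proposition \ref{growth} then gives the bound on $|U|_k$.

For theorem \ref{main2}, choose $\gamma'$ with $\max(1,\gamma)<\gamma'<4/3$, and set
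\[
R=\lceil|\log\epsilon|^{\gamma'-1}\rceil,\qquad k=\lceil A_1R^3\rceil .
\]
Since $3(\gamma'-1)<1$, both $k\log k$ and $R^2\log(R|\log\epsilon|)$ are $o(|\log\epsilon|)$. By lemma \ref{K}, $K(R,k)\le k^{Ck}$. Replace $\epsilon$ by a fixed multiple $\epsilon'$, so that $|U(0)|_{k_2}\le\epsilon'/2$. For small $\epsilon$, condition (\ref{cond}) holds for $\epsilon'$, and $|U(0)|_k\le\epsilon Ak^{Ak}\le\frac12\epsilon'^{\,4/5}$. Proposition \ref{key} thus applies to all $C_0^\infty$ data close enough to $U(0)$ for the norm $|\cdot|_k$. It gives a lifespan at least $\exp(c|\log\epsilon|^{\gamma'})\ge\exp(|\log\epsilon|^\gamma)$, with the required bound.

It remains to pass to general data, which we approximate by $C_0^\infty$ data for the norm $|\cdot|_k$. The difference $w$ of two solutions that are small for $|\cdot|_{k_0}$ solves (\ref{lin}), with $\|f\|_0\le C(\|w\|_1+\|\partial_tw\|_0)$. By (\ref{E0}) and Gronwall's lemma, this gives uniqueness. It also shows that the approximate solutions converge for $|\cdot|_0$, uniformly on the interval considered.

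By proposition \ref{growth}, the approximate solutions are bounded for $|\cdot|_{k'}$, where $k'=k$ in theorem \ref{main} and $k'=k_2$ in theorem \ref{main2}. They therefore converge for $|\cdot|_{k'-1}$, and the limit solves (\ref{KG}) with the same bounds. Finally, for $\Gamma\in\mathcal D_{k'}$, the function $\Gamma v$ solves (\ref{lin}) with Lipschitz coefficients and $f\in L^\infty_tL^2_x$. The usual regularization argument for linear hyperbolic equations shows that it is continuous in time in the energy space. This gives the stated regularity.
\end{proof}

\end{document}
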